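\documentclass[10pt,a4paper]{amsart}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sing}{\mathrm{Sing}}

\begin{document}

\title{Higher normality in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\Ps^N$ be a complex projective manifold of dimension $n$ and
codimension $c$, and let $j\geq 2$. We prove that $X$ is $j$--normal as soon as
$n\geq 2jc$. This is Zak's conjectured bound $n>(j+1)(c-1)$ up to a factor
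smaller than $2c/(c-1)$. In the same range, the forms of degree at most $j$
vanishing on $X$ define a complete intersection, which is smooth along $X$ and
is the union of the $(j+1)$--secant lines. Their degrees are determined by the
Chern classes of the normal bundle.
\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $X\subset\Ps^N$ is a smooth, irreducible complex projective variety
of dimension $n$ and codimension $c\geq 1$, contained in no hyperplane. It is
called \emph{$j$--normal} if the restriction map
$H^0(\Ps^N,\cO(j))\to H^0(X,\cO_X(j))$ is surjective. Complete intersections are
$j$--normal for all $j$, so Hartshorne's conjecture \cite{H} predicts the same
for every $X$ with $n>2c$. Zak's theorem on linear normality \cite{Zak} states
that $X$ is $1$--normal when $n>2(c-1)$. For higher $j$ there is
\emph{Zak's conjecture} (see \cite{GP}, \S 5), according to which $X$ is
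$j$--normal when
\begin{equation}\label{eq:zak}
n>(j+1)(c-1).
\end{equation}

In codimension two, Ran \cite{Ran2} proved $j$--normality for
$n>(j+1)(3j-1)$, and Alzati and Ottaviani \cite{AO} obtained a bound linear in
$j$. Quadratic normality in small codimension was studied by means of vanishing
theorems in \cite{PLS} and \cite{Ein}. For arbitrary $j$ and $c$, Brandigi
\cite{Br} extended Ran's method. She proved $j$--normality when
$$
n\geq 2(c+1)j+c\quad\text{and}\quad n>(j+1)\bigl((c+1)j-1\bigr),
$$
under the additional hypothesis that the $(j+1)$--secant lines of $X$ fill
$\Ps^N$. This hypothesis fails whenever $X$ lies on a hypersurface of degree $j$.

Our main result, proved in \S\ref{sec:proof}, has no hypothesis on the secant
lines, and its bound is linear in both $j$ and $c$.

\begin{theorem}\label{main}
Let $j\geq 2$ and assume that
\begin{equation}\label{eq:range}
n\geq 2jc.
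\end{equation}
Then:

\smallskip
$(i)$ $X$ is $j$--normal;

\smallskip
$(ii)$ the forms of degree at most $j$ vanishing on $X$ generate the ideal of an
irreducible, normal complete intersection $W_j$, which is smooth along $X$;

\smallskip
$(iii)$ $W_j$ is the union of the $(j+1)$--secant lines of $X$.
\end{theorem}

Here lines contained in $X$ count as secant lines, and $W_j=\Ps^N$ is allowed.
Assertion $(i)$ extends to degenerate varieties by passing to the linear span.
The heart of the proof is the construction of a new equation of $X$ of degree
$k$ whenever the $(k+1)$--secant lines fail to fill the variety defined by the
equations already found.

In \S\ref{sec:eq} we read off the degrees of the equations of $W_j$ from the
Chern classes of the normal bundle. We also deduce Hartshorne's conjecture for
varieties cut out set--theoretically in degree at most $n/2c$
(Corollary \ref{ci}). We do not prove Zak's conjecture in the whole range
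\eqref{eq:zak}. In \S\ref{sec:rest} we show that, for $n\geq 4c$, a
counterexample would have an integer Chern root $k$ with $n/2c<k\leq j$
(Theorem \ref{rest}).

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\begin{remark}\label{facts}
$(i)$ We denote by $H$ the hyperplane class and its pull--backs. We will use the
following three theorems.

\emph{Zak} \cite{Zak}: if $n>2(c-1)$, the secant variety of $X$ is $\Ps^N$.

\emph{Barth} \cite{Barth}: the map $H^i(\Ps^N,\mathbb Q)\to H^i(X,\mathbb Q)$ is
bijective for $i\leq n-c$.

\emph{Fulton--Hansen} \cite{FH}: if $f:A\to\Ps^N$ and $g:B\to\Ps^N$ are morphisms
from irreducible projective varieties with $\dim f(A)+\dim g(B)>N$, then
$A\times_{\Ps^N}B$ is nonempty and connected.

\smallskip
$(ii)$ A \emph{$k$--secant} is a pair $(\ell,D)$, where $\ell$ is a line and $D$
is an effective divisor of degree $k$ on $\ell$ which is a subscheme of $X$. We
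write $S_k$ for the union of the lines $\ell$ which occur; it is a closed set.
In the smooth variety of all pairs $(\ell,D)$, the $k$--secants are locally
defined by $kc$ equations. So each component of the variety of $k$--secants has
dimension at least
\begin{equation}\label{eq:dim}
2N-2-k(c-1).
\end{equation}
The same holds if one point of $D$ is marked, or if all its points are ordered,
since these operations are finite flat base changes. Likewise, each component of
the variety of $k$--secants through a point $p\notin X$ has dimension at least
$N-1-k(c-1)$.

For a family of $k$--secants parametrized by $T$, we denote by $\pi:\cU_T\to T$
the universal line, by $\bD\subset\cU_T$ the universal divisor, and by
$\ev:\cU_T\to\Ps^N$ the natural map. The line bundle $\cO(kH-\bD)$ is trivial on
the fibres of $\pi$, so it comes from $T$. Suppose that all the lines pass
through a point $p\notin X$. Restricting to the section defined by $p$, we get
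\begin{equation}\label{eq:cone}
\cO(\bD)\cong\cO(kH)\quad\text{on }\cU_T.
\end{equation}

\smallskip
$(iii)$ Let $T$ be irreducible and projective, with $\dim T\geq N$. Assume that
the map from $T$ to the Grassmannian is generically finite and that the general
line is not contained in $X$. The fibres of $\ev$ then have positive dimension
at every point. Hence a general point of $T$ lies on an irreducible complete
curve whose lines are not all equal and pass through a fixed point $p\notin X$.
We call such a curve a \emph{cone curve}. A line bundle on $T$ having negative
degree on all cone curves has no nonzero section.

\smallskip
$(iv)$ An \emph{envelope} of $X$ is a scheme $W$ defined by forms
$F_1,\dots,F_r$, with $r\geq 0$, which vanish on $X$ and have independent
differentials at every point of $X$. We write $d_i=\deg F_i$, and we denote by
$e=c-r$ the codimension of $X$ in $W$.

Assume $n>c$. Every component of $W$ has dimension at least $n$, hence meets $X$,
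and $W$ is smooth of codimension $r$ along $X$. So $W$ is an integral complete
intersection, and $W=X$ if $e=0$. Since $\Sing(W)$ misses $X$, we have
\begin{equation}\label{eq:sing}
\dim\Sing(W)\leq c-1.
\end{equation}
In particular $W$ is normal. Every section of $\cO_W(k)$ is the restriction of a
form, and every form vanishing on $W$ belongs to $(F_1,\dots,F_r)$. If all
$d_i\leq k$, then $W$ contains $S_{k+1}$, as well as the line of every
$k$--secant through a point of $W\setminus X$.

\smallskip
$(v)$ Assume $n\geq 3c$. By Barth's theorem, each Chern class of the normal
bundle $\cN_{X,\Ps^N}$ is a rational multiple of a power of $H$. The same then
holds for $\cN_{X,W}$. We define polynomials $P$ and $P_W$ by
$$
c_c(\cN_{X,\Ps^N}(-t))=P(t)H^c,\qquad c_e(\cN_{X,W}(-t))=P_W(t)H^e.
$$
The roots of $P$ are the \emph{Chern roots} of $X$. The normal bundle sequence
and the self--intersection formula give
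\begin{equation}\label{eq:P}
P(t)=P_W(t)\prod_{i=1}^r(d_i-t),\qquad P(0)=\deg X.
\end{equation}
\end{remark}

We first treat the case in which the secant lines fill an envelope. The idea of
extending a section by interpolation along them comes from Ran's work
\cite{Ran2} (see also \cite{Br}).

\begin{proposition}\label{interp}
Assume that $n>c$ and $n>(k+1)(c-1)$. If $S_{k+1}$ is an envelope $W$ of $X$,
then $X$ is $k$--normal.
\end{proposition}

\begin{proof}
Let $s\in H^0(X,\cO_X(k))$. We claim that, for every $(k+2)$--secant $(\ell,D)$,
the section $s|_D$ extends to a form of degree $k$ on $\ell$.

Let $T$ be a component of the variety of $(k+2)$--secants. By \eqref{eq:dim} we
have $\dim T\geq N$. If the lines of $T$ lie in $X$, the claim is clear.
Otherwise, the obstruction to extending $s|_D$ is a section of the line bundle
$R^1\pi_*\cO(kH-\bD)$ on $T$. By \eqref{eq:cone}, on a cone curve this bundle is
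$R^1\pi_*\cO(-2H)$, the dual of the Pl\"ucker bundle, and so has negative
degree. The claim follows from Remark \ref{facts}, $(iii)$.

Now let $K$ be a component of the variety of $(k+1)$--secants whose lines cover
$W$. For $(\ell,D)\in K$ there is a unique form of degree $k$ on $\ell$ which
agrees with $s$ on $D$. These forms give a section $q$ of $\cO(kH)$ on $\cU_K$.
If $x\in\ell\cap X$, then $q(\ell,D,x)=s(x)$. This is clear for $x\in D$, and
otherwise it follows from the claim applied to $D+x$.

The section $q$ descends to the Stein factorization of $\ev:\cU_K\to W$. Since
$W$ is normal, its trace, divided by the degree of the finite map, is a section
$F$ of $\cO_W(k)$. For general $p\in W$, the value $F(p)$ is an average of values
of $q$ on $\ev^{-1}(p)$. Letting $p$ tend to $x\in X$ and using the properness of
$\ev$, we get $F(x)=s(x)$. As $F$ is the restriction of a form, we are done.
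\end{proof}

Theorem \ref{main} is thus reduced to the case $k=j$ of the next statement.

\begin{proposition}\label{key}
Assume \eqref{eq:range}, with $j\geq 2$. For $1\leq k\leq j$, the forms of degree
at most $k$ vanishing on $X$ generate the ideal of an envelope $W_k$, and
$W_k=S_{k+1}$.
\end{proposition}

Its proof needs four lemmas. The first concerns deformations of secants inside
an envelope; for $W=\Ps^N$, compare the general projection theorem of Gruson and
Peskine \cite{GP}.

Let $W\neq X$ be an envelope. Let $K_k$ be the scheme of $k$--secants $(\ell,D)$
with $\ell\subset W$. For $p\in W\setminus X$, let $\Sigma_k(p)\subset K_k$ be the
subscheme where $p\in\ell$. The lines of $W$ through $p$ are defined by
$\sum d_i$ equations in $\Ps^{N-1}$, and the condition $D\subset X$ locally
imposes $ke$ further equations. So each component of $\Sigma_k(p)$ has dimension
at least
$$
m_k:=N-1-\sum_{i=1}^r d_i-k(e-1).
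$$
If all $d_i\leq k$, then
\begin{equation}\label{eq:m}
m_k\geq N-1-k(c-1).
\end{equation}

Suppose that $(\ell,D)\in K_k$ and that $\ell$ misses $\Sing(W)$. The map of
ideals $\cI_{X,W}\to\cO_\ell(-D)$ induces a map $\cO_D(D)\to\cN_{X,W}|_D$, whose
cokernel we call $\cQ$. The map $T_\ell|_D\to\cN_{X,W}|_D$ factors through
$\cO_D(D)$. Hence there is a natural surjection $\cN_{\ell,W}\to\cQ$, and we set
$$
\cM=\cM_{\ell,D}:=\ker(\cN_{\ell,W}\to\cQ).
$$
This is a vector bundle on $\ell$ containing $\cN_{\ell,W}(-D)$.

\begin{lemma}\label{def}
In this situation the following hold.

\smallskip
$(i)$ The Zariski tangent space to $K_k$ at $(\ell,D)$ maps into
$H^0(\cM)\subset H^0(\cN_{\ell,W})$.

\smallskip
$(ii)$ Suppose that $\cM$ is spanned. Then $K_k$ is smooth at $(\ell,D)$, and the
lines of the component through this point cover $W$. Moreover $\Sigma_k(p)$ is
smooth of dimension $m_k$ at $(\ell,D)$, for every $p\in\ell\setminus X$.

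\smallskip
$(iii)$ If $p\in W$ is general, then $\cM_{\ell,D}$ is spanned for every
$(\ell,D)\in\Sigma_k(p)$ such that $\ell$ misses $\Sing(W)$.

\smallskip
$(iv)$ Assume \eqref{eq:range}, $k\leq j+1$, and all $d_i\leq k$. If $p\in W$ is
general, then $\Sigma_k(p)$ is empty or of pure dimension $m_k$, and its singular
locus has dimension at most $c-1$.
\end{lemma}

\begin{proof}
The pairs $(\ell,D)$ with $\ell\subset W$ form a $\Ps^k$--bundle over the Fano
scheme of $W$. In this bundle $K_k$ is locally defined by $ke$ equations, whose
differential takes values in $H^0(\cN_{X,W}|_D)$. On the vertical tangent space
$H^0(\cO_D(D))$, the differential is the map used to define $\cQ$. The induced map
on the quotients is $H^0(\cN_{\ell,W})\to H^0(\cQ)$. This proves $(i)$.

If $\cM$ is spanned, so is $\cN_{\ell,W}$. Then the Fano scheme is smooth at
$\ell$, and so is its subscheme of lines through $p$, which has dimension
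$N-1-\sum d_i$ there. Since $H^1(\cM(-p))=0$, the map
$H^0(\cN_{\ell,W}(-p))\to H^0(\cQ)$ is onto. This gives both smoothness assertions
in $(ii)$. The tangent space to $K_k$ maps onto $H^0(\cM)$, so the map
$\ev:\cU_{K_k}\to W$ is submersive at a general point of $\ell$. This completes
$(ii)$.

For $(iii)$, stratify the reduced scheme of $\cU_{K_k}$ by finitely many smooth
varieties, and apply generic smoothness to each of them. For general $p$, the
Zariski tangent space at every point of $\ev^{-1}(p)$ then surjects onto $T_pW$.
By $(i)$, the bundle $\cM$ is spanned at $p$. A vector bundle on $\Ps^1$ which is
spanned at one point is spanned.

By \eqref{eq:sing}, the members of $\Sigma_k(p)$ whose line meets $\Sing(W)$ form
a set of dimension at most $c-1$. Under the hypotheses of $(iv)$ we have
$m_k\geq c$ by \eqref{eq:m}. So $(iv)$ follows from $(ii)$ and $(iii)$.
\end{proof}

The second lemma is a version, relative to $W$, of Ran's count of multisecant
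lines by top Chern classes (see \cite{Ran1} and \cite{Br}).

\begin{lemma}\label{chern}
Assume $n\geq 3c$. Let $W\neq X$ be an envelope with all $d_i\leq k$, such that
$W\subset S_k$.

\smallskip
$(i)$ If $n\geq k(c-1)$ and $P_W(k)\neq 0$, then $S_{k+1}=W$.

\smallskip
$(ii)$ If \eqref{eq:range} holds, $k\leq j$ and $S_{k+1}=W$, then $P_W(k)>0$.
\end{lemma}

\begin{proof}
Let $p\in W$ be general and let $T$ be a reduced irreducible component of
$\Sigma_k(p)$. Put $C=\cU_T$. In both cases $\dim C\geq c$. We take degrees with
respect to $H$, and we note that $\deg C>0$.

The scheme $\ev^{-1}(X)$ contains the Cartier divisor $\bD$. Let $R$ be the
residual scheme. Its points are the triples $(\ell,D,x)$ with $D+x\subset X$. The
residual intersection theorem (\cite{Fulton}, Theorem 9.2), applied to the
regular embedding $X\subset W$, gives
$$
X\cdot_W C=\sum_{a=1}^{e}(-1)^{a-1}c_{e-a}(\cN_{X,W})\,\bD^a+\rho .
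$$
Here $\rho$ is a class of dimension $\dim C-e$ supported on $R$. It is a nonzero
effective cycle if $R$ is nonempty of that dimension.

By the excess intersection formula (\cite{Fulton}, Theorem 6.3) and B\'ezout's
theorem, we have $\prod d_i\cdot\deg(X\cdot_WC)=\deg X\cdot\deg C$. Hence
$\deg(X\cdot_WC)=P_W(0)\deg C$ by \eqref{eq:P}. Using \eqref{eq:cone} we find
$$
\deg\rho=P_W(k)\deg C.
$$

In case $(i)$ it follows that $R\neq\emptyset$, so $p\in S_{k+1}$. In case $(ii)$
we can choose $T$ so that $R\neq\emptyset$. Since $R$ is finite over
$\Sigma_{k+1}(p)$, Lemma \ref{def}, $(iv)$, gives
$$
\dim R\leq m_{k+1}=m_k+1-e=\dim C-e.
$$
The opposite inequality holds because $R$ is locally defined by $e$ equations.
Therefore $\deg\rho>0$.
\end{proof}

The third lemma produces an equation of $X$ from a section of the twisted
conormal bundle which is given only along a subvariety.

\begin{lemma}\label{equation}
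Assume \eqref{eq:range} and $2\leq k\leq j$. Let $W\neq X$ be an envelope with
all $d_i\leq k$, such that $W\subset S_k$ and $S_{k+1}\neq W$. Suppose there are
an irreducible projective variety $B$ with $\dim B\geq kc$, a finite morphism
$f:B\to X$, and a nowhere vanishing section $\theta$ of $f^*\cN_{X,W}^\vee(k)$.
Then some form of degree $k$ vanishes on $X$ but not on $W$.
\end{lemma}

\begin{proof}
Let $T$ be the reduced projective scheme of triples $t=(b,\ell,D)$ with $b\in B$,
$(\ell,D)\in K_k$ and $f(b)\in D$. The map $\cI_{X,W}\to\cO_\ell(-D)$ sends
$\theta(b)$ to an element of the fibre of $\cO_\ell(kH-D)$ at $f(b)$. This line
bundle is trivial on $\ell$, so the element extends uniquely to a section. We
obtain a form $F_t$ of degree $k$ on $\ell$ which vanishes on $D$. Since
$\cO(kH-\bD)$ comes from $T$, the forms $F_t$ fit together into a section $\Phi$
of $\cO(kH)$ on $\cU_T$. Fix a general point $p\in W$.

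\smallskip
\emph{Step 1: $\Sigma_k(p)$ is irreducible.} Since $p\notin S_{k+1}$, we have
$\ell\cap X=D$ as schemes for all $(\ell,D)\in\Sigma_k(p)$. So $\Sigma_k(p)$ maps
injectively to the space $\Ps^{N-1}$ of lines through $p$. By \eqref{eq:m}, any
two of its components meet in dimension at least
$$
2m_k-(N-1)\geq N-1-2k(c-1)\geq c.
$$
By Lemma \ref{def}, $(iv)$, they share a smooth point of $\Sigma_k(p)$, so they
coincide.

\smallskip
\emph{Step 2: $\Phi$ descends to $W$.} Let $C$ be the universal line over the
reduced scheme of $\Sigma_k(p)$. It is irreducible, and
$$
\dim\ev(C)+\dim f(B)\geq N-k(c-1)+kc>N.
$$
By the Fulton--Hansen theorem, $B\times_{\Ps^N}C$ is nonempty and connected. As
$\ell\cap X=D$ for these lines, this fibre product is, as a set, the fibre of
$\ev:\cU_T\to W$ over $p$. Thus $\Phi$ takes a single value on that fibre.

Let $T'$ be the union of the components of $T$ whose lines cover $W$. For each
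such component, $\Phi$ descends to the Stein factorization of $\ev$, and it is
constant on the general fibre of the finite map to $W$. So it is the pull--back
of its normalized trace, which is regular because $W$ is normal. The traces of
the various components agree at a general point. Hence there is a section
$F\in H^0(\cO_W(k))$ such that
$$
F|_\ell=F_t\quad\text{for all }t=(b,\ell,D)\in T'.
$$

\smallskip
\emph{Step 3: $F$ vanishes on $X$.} Let $x\in X$, and choose $t=(b,\ell,D)\in T'$
with $x\in\ell$. If $x\in D$, then $F(x)=0$. Otherwise, consider the variety of
triples $(b',\ell',D')$, where $(\ell',D')$ is a $(k+1)$--secant and
$f(b')\in D'$. Let $G$ be a component containing $(b,\ell,D+x)$. Since $X$ is
smooth, \eqref{eq:dim} gives
$$
\dim G\geq 2N-2-(k+1)(c-1)+kc-n=N+k-1\geq N.
$$

The lines of $G$ lie in $W$. So, as above, $\theta$ defines a section on $G$ of
the restriction of $\cO(kH-\bD)$ to the marked point $f(b')$. Now $\bD$ has
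degree $k+1$ on the lines. If the lines of $G$ lie in $X$, this section is zero
by construction. If not, by \eqref{eq:cone} the line bundle restricts to $-f^*H$
on a cone curve. There it has negative degree, because $f(b')$ moves when the
line does. So the section is zero by Remark \ref{facts}, $(iii)$.

The divisors $D$ and $D+x$ agree near $f(b)$. Therefore $F_t=0$, and again
$F(x)=0$.

\smallskip
\emph{Step 4: $F\neq 0$.} The fibre over $p$ in Step 2 is also $B\times_X\bD$,
with $\bD\subset C$. So its dimension is at least $kc+m_k-n\geq c$. It is finite
over the space of lines through $p$. By \eqref{eq:sing}, it therefore contains a
point $t=(b,\ell,D)$ such that $\ell$ misses $\Sing(W)$. As $p$ is general, every
component of $T$ through $t$ belongs to $T'$.

Let $\widetilde W$ be the blow--up of $W$ along $X$, with exceptional divisor
$E$. The strict transform of $\ell$ meets $E$ in $D$. The restriction of
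$T_{\widetilde W}$ to it is the kernel of $T_W|_\ell\to\cQ$, which is an
extension of $\cM_{\ell,D}$ by $T_\ell$. By Lemma \ref{def}, $(iii)$, the strict
transform is a free rational curve. Hence its small deformations pass through
all points of a neighbourhood of any given one of its points (\cite{Kollar},
II.3.5.4).

In particular there is an arbitrarily small deformation through a point
$\nu\in E$, lying over $f(b)$, with $\theta(b)(\nu)\neq 0$. It projects to a line
$\ell'\subset W$ which meets $X$ in a divisor $D'$ of degree $k$, and
$t'=(b,\ell',D')$ belongs to $T'$. A local function representing $\theta(b)$
generates the ideal of $E$ at $\nu$. So it generates the ideal of $D'$ in $\ell'$
at $f(b)$. This means that $F_{t'}\neq 0$. Thus $F\neq 0$, and any form
restricting to $F$ has the required properties.
\end{proof}

The last lemma provides $B$ and $\theta$. We start from covectors which obstruct
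the deformations of the $(k+1)$--secants. Each time these covectors acquire a
zero we divide it out, which lowers their degree. Lemma \ref{chern} will show
that the degree cannot in fact drop.

\begin{lemma}\label{section}
Assume \eqref{eq:range} and $2\leq k\leq j$, and suppose that Proposition
\ref{key} holds in all degrees smaller than $k$. Let $W$ be an envelope defined
by the equations of $W_{k-1}$, possibly together with some forms of degree $k$.
If $S_{k+1}\neq W$, then $W\neq X$, and there exist $B$, $f$ and $\theta$ as in
Lemma \ref{equation}.
\end{lemma}

\begin{proof}
Let $R$ be the variety of tuples $(\ell,x_1,\dots,x_{k+1})$ such that
$(\ell,\sum x_a)$ is a $(k+1)$--secant. For $x\in X$, the lines $\ell$ through
$x$ on which the divisor $(k+1)x$ is contained in $X$ are defined by $kc$
homogeneous equations in $\Ps^{N-1}$. These are the Taylor terms of orders
$1,\dots,k$ of $c$ local equations of $X$. Since $kc\leq N-1$, the map
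$x_1:R\to X$ is onto.

Choose a component $R_0$ of $R$ which maps onto $X$, and let $Y$ be the union of
its lines. Then $Y$ is irreducible, $X\subset Y\subset W$ and $Y\neq W$. In
particular $W\neq X$. Let $s\leq c$ be the codimension of $Y$ in $\Ps^N$.

\smallskip
\emph{Step 1: covectors along a line.} For $0\leq w\leq k$, let $W^{(w)}$ be the
envelope defined by the $F_i$ with $d_i\leq w$. Thus $W^{(k)}=W$, and
$W^{(w)}=W_w$ for $1\leq w<k$. For a line $\ell\subset W$ meeting $X$, put
$$
E_w(\ell)=H^0\bigl(\cN^\vee_{\ell,\Ps^N}(w)\bigr)\Big/
\bigoplus_{d_i\leq w}H^0\bigl(\cO_\ell(w-d_i)\bigr)\,dF_i .
$$
The $dF_i$ are independent at a general point of $\ell$. So the sum is direct,
and the spaces $E_w(\ell)$ form a vector bundle $E_w$ over any family of such
lines. Note that $E_0=0$.

Let $q\in\ell$ be a smooth point of $W$. An element $\theta\in E_w(\ell)$ has a
value $\theta(q)$ in the fibre at $q$ of $\Omega_{W^{(w)}}(w)$. For $w\geq 1$,
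multiplication by a linear equation of $q$ on $\ell$ gives an isomorphism
\begin{equation}\label{eq:div}
E_{w-1}(\ell)\ \cong\ \{\theta\in E_w(\ell)\,:\,\theta(q)=0\}.
\end{equation}
Indeed, if $\theta(q)=0$, we can modify a representative by multiples of the
$dF_i$ with $d_i\leq w$ so that it vanishes at $q$, and then divide. Injectivity
follows from the independence of the $dF_i(q)$.

Let $D\subset\ell\cap X$ be a divisor. We say that $\theta\in E_w(\ell)$ is
\emph{adapted} to $D$ if:

\smallskip
$(a)$ its image in $\Omega_X(w)|_D$ is zero;

$(b)$ it annihilates $T_qY$ at every point $q\in\ell$ which is a smooth point of
$Y$.

\smallskip\noindent
We only use this notion for lines $\ell\subset Y$. Both conditions are
independent of the representative. Dividing an adapted $\theta$ by means of
\eqref{eq:div} yields an element adapted to $D-q$ if $q\in D$, and to $D$ if
$q\notin D$.

\smallskip
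\emph{Step 2: for general $(\ell,D)\in R_0$ there is a nonzero
$\theta\in E_k(\ell)$ adapted to $D$.} Let $\mathcal C$ be the cokernel of the
map $\bigoplus\cO_\ell(-d_i)\to\cN^\vee_{\ell,\Ps^N}$. Since all $d_i\leq k$, we
have $E_k(\ell)=H^0(\mathcal C(k))$. If $\ell$ meets $\Sing(W)$, then
$\mathcal C$ has torsion, supported away from $D$. Any nonzero torsion section
is then adapted.

Assume that $\ell$ misses $\Sing(W)$, so that $\mathcal C=\cN^\vee_{\ell,W}$. The
variety $R_0$ maps onto a component of $K_{k+1}$, and $Y\neq W$. By Lemma
\ref{def}, $(ii)$, the bundle $\cM=\cM_{\ell,D}$ is not spanned. Hence
$\cM^\vee(-1)\cong\cM^\vee(kH-D)$ has a nonzero section $\theta$.

Now $\cM^\vee(-D)$ is the subsheaf of $\cN^\vee_{\ell,W}$ formed by the covectors
whose pairing with $\cM$ vanishes on $D$. So $\theta\in E_k(\ell)$. It satisfies
$(a)$ because $T_X|_D$ maps to zero in $\cQ$. Moreover $\theta$ pairs to zero
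with $H^0(\cM)$, since $H^0(\cO_\ell(-1))=0$. By Lemma \ref{def}, $(i)$, and
generic smoothness, for general $q\in\ell$ the space $T_qY/T_q\ell$ consists of
values of sections of $\cM$. This gives $(b)$ for general $q$, and then for all
$q$ by continuity.

\smallskip
\emph{Step 3: a family through a point.} Fix a general point $z\in Y$. It is a
smooth point of both $Y$ and $W$. We construct an irreducible closed subvariety
$T\subset R$ such that:

\smallskip
-- all its lines pass through $z$ and lie in $Y$, and $x_a\neq z$ on $T$ for all
$a$;

-- the map from $T$ to the Grassmannian is finite;

-- its general member carries a nonzero adapted $\theta\in E_k(\ell)$;

-- its dimension satisfies
\begin{equation}\label{eq:T}
\dim T\geq N-1-(k+1)c+s.
\end{equation}

By \eqref{eq:dim}, the lines of $R_0$ form a family of dimension at least
$2N-2-(k+1)c$. Hence each component of the family of those through $z$ has
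dimension at least the right side of \eqref{eq:T}. As $z$ is general, the general
line of such a component is a general line of $R_0$.

If $Y\neq X$, then $z\notin X$, and we take for $T$ a component of the locus in
$R_0$ where $z\in\ell$. If $Y=X$, we take a component of the family of lines of
$R_0$ through $z$. We then set $x_1=\dots=x_{k+1}=\ell\cap\Lambda$, where
$\Lambda$ is a fixed hyperplane not containing $z$. In this case $(b)$ implies
$(a)$ for every divisor on $\ell$, so Step 2 applies.

It follows that, in the bundle of one--dimensional subspaces of $E_k$ over $T$,
there is an irreducible closed subvariety $Z_k$ which maps onto $T$ and whose
general point is adapted. By continuity all its points are adapted.

\smallskip
\emph{Step 4: dividing out the zeros.} We define irreducible closed subvarieties
$Z_k\supset Z_{k-1}\supset\cdots$ inductively. On $Z_w$ there will be a list of at
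least $w+1$ of the sections $x_a$, and a line subbundle $L_w\subset E_w$ whose
elements are adapted to the sum of the sections in the list. On $Z_k$ we take
the full list and the tautological subbundle.

Suppose that $Z_w$ has been defined, and let $q$ be either $z$ or a section in
the list. By $(a)$ and $(b)$, evaluation at $q$ maps $L_w$ to
$$
x_a^*\cN^\vee_{X,W^{(w)}}(w)\quad\text{if }q=x_a,\qquad\qquad
\cN^\vee_{Y,W^{(w)}}(w)|_z\otimes\cO_{Z_w}\quad\text{if }q=z.
$$
These bundles have rank at most $c$. If one of the evaluation maps has a zero,
let $Z_{w-1}$ be a component of its zero locus. Then
$\dim Z_{w-1}\geq\dim Z_w-c$. On $Z_{w-1}$ we define $L_{w-1}$ by \eqref{eq:div},
and we remove $q$ from the list if $q\neq z$.

Since $E_0=0$, the process stops at some $w\geq 1$. For this $w$, none of the
evaluation maps has a zero. So evaluation at $z$ defines a morphism from $Z_w$ to
a projective space of dimension at most $s-1$. Let $B$ be a component of a
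nonempty fibre. By \eqref{eq:T}, and because $N\geq(2k+1)c$, we have
\begin{equation}\label{eq:B}
\dim B\geq N-(k+1)c-(k-w)c\geq wc.
\end{equation}

On $B$, the bundle $L_w$ is trivialized by requiring $\theta(z)$ to equal a fixed
nonzero covector. Each fibre of $B\to T$ is therefore a complete subvariety of an
affine space, and so is finite. Let $x_a$ be a section in the list. Since $\ell$
is the line joining $z$ and $x_a$, the morphism $f=x_a:B\to X$ is finite.
Evaluation at $x_a$ gives a nowhere vanishing section of
$f^*\cN^\vee_{X,W^{(w)}}(w)$.

The top Chern class of this bundle is thus zero on $B$. Its rank is at most $c$,
we have $\dim B\geq c$ by \eqref{eq:B}, and $f^*H$ is ample. Hence
$P_{W^{(w)}}(w)=0$. If $w<k$, then $W^{(w)}=W_w=S_{w+1}$, and this contradicts
Lemma \ref{chern}, $(ii)$. So $w=k$, and \eqref{eq:B} gives $\dim B\geq kc$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
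We use induction on $k$. For $k=1$ we have $W_1=\Ps^N$, and $S_2=\Ps^N$ by Zak's
theorem.

Let $k\geq 2$. Add forms of degree $k$ to the equations of $W_{k-1}$ for as long
as the result is still an envelope, and call $W$ the envelope finally obtained.
We have $W\subset W_{k-1}=S_k$.

We claim that every form $F$ of degree $k$ which vanishes on $X$ also vanishes on
$W$. Suppose not. By the maximality of $W$, the section $dF$ of
$\cN^\vee_{X,W}(k)$ has a nonempty zero locus $Z$, and $\dim Z\geq n-c$. Pick
$p\in W$ with $F(p)\neq 0$. By Remark \ref{facts}, $(ii)$, the lines of the
$k$--secants through $p$ sweep out a cone of dimension at least
$N-k(c-1)\geq 2c$. This cone meets $Z$. So there is a $k$--secant $(\ell,D)$
through $p$ such that $\ell$ contains a point $y\in Z$, and we know that
$\ell\subset W$.

The form $F|_\ell$ is nonzero, has degree $k$ and vanishes on $D$. Hence its
divisor is exactly $D$, and in particular $y\in D$. On the other hand, $dF(y)=0$
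means that $F|_W\in\mathfrak m_y\,\cI_{X,W}$ near $y$. So $F|_\ell$ vanishes on
$D+y$. This contradiction proves the claim.

Thus the ideal of $W$ is generated by all forms of degree at most $k$ vanishing
on $X$, that is, $W=W_k$. If $S_{k+1}$ were different from $W$, Lemmas
\ref{section} and \ref{equation} would give a form contradicting the claim.
Therefore $S_{k+1}=W_k$. This completes the induction, and with Proposition
\ref{interp} it proves Theorem \ref{main}.
\end{proof}

\begin{remark}
Building a complete intersection one equation at a time, while keeping it smooth
along $X$, is a device also used by Fedorov (\cite{Fed}, Lemma 3.1) in his proof
of the Barth--Ionescu conjecture. In his setting $X$ is Fano and, in
characteristic zero, the equations are supplied by Riemann--Roch and Kodaira
vanishing. Here there is no assumption on the degree or on the canonical class
of $X$.
\end{remark}

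\section{Results on equations of low degree}\label{sec:eq}

If $X$ lies on a hypersurface of degree $j$, its $(j+1)$--secant lines cannot
fill $\Ps^N$. The converse was studied by Ran \cite{Ran1} in codimension two, and
it is discussed in general in \cite{GP}, \S 5. By Theorem \ref{main}, $(iii)$, it
holds in the range \eqref{eq:range}. In this range the equations can also be
counted by means of the polynomial $P$ of Remark \ref{facts}, $(v)$.

\begin{proposition}\label{roots}
Assume $k\geq 2$ and $n\geq 2kc$. Then the number of minimal generators of degree
$k$ of the homogeneous ideal of $X$ equals the multiplicity of $k$ as a root of
$P$.
\end{proposition}

\begin{proof}
The equations $F_1,\dots,F_r$ of $W_k$ form a regular sequence and generate the
ideal of $X$ in degrees at most $k$. So they are minimal generators in these
degrees. By \eqref{eq:P}, it is enough to see that $P_{W_k}(k)\neq 0$. If
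$W_k=X$, then $P_{W_k}=1$. Otherwise the assertion follows from Proposition
\ref{key} and Lemma \ref{chern}, $(ii)$.
\end{proof}

\begin{corollary}\label{ci}
Assume $j\geq 2$ and $n\geq 2jc$. The following are equivalent:

\smallskip
$(i)$ $X$ is a complete intersection of hypersurfaces of degree at most $j$;

\smallskip
$(ii)$ $X$ is cut out set--theoretically by forms of degree at most $j$;

\smallskip
$(iii)$ every $(j+1)$--secant line of $X$ is contained in $X$;

\smallskip
$(iv)$ all Chern roots of $X$ belong to $\{2,\dots,j\}$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} and Proposition \ref{roots}, each condition is equivalent
to $W_j=X$.
\end{proof}

\begin{remark}
There is no restriction on the number of equations in Corollary \ref{ci},
$(ii)$. For varieties cut out scheme--theoretically by quadrics, Ionescu and
Russo \cite{IR} proved that $X$ is a complete intersection in the larger range
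$n>2c$.
\end{remark}

\section{The remaining range}\label{sec:rest}

Between \eqref{eq:range} and \eqref{eq:zak} we have only the following partial
result.

\begin{theorem}\label{rest}
Assume $n\geq 4c$ and $n>(j+1)(c-1)$. If no integer $k$ with $n/2c<k\leq j$ is a
Chern root of $X$, then $X$ is $j$--normal.
\end{theorem}

\begin{proof}
Put $h=\lfloor n/2c\rfloor\geq 2$ and $W=W_h$. By Theorem \ref{main}, and by
Zak's theorem for $j=1$, we may assume $j>h$. We may also assume $W\neq X$, since
a complete intersection is $j$--normal. We know that $S_{h+1}=W$.

For $h<k\leq j$, the hypothesis and \eqref{eq:P} give $P_W(k)\neq 0$. Applying
Lemma \ref{chern}, $(i)$, successively to $k=h+1,\dots,j$, we obtain $S_{j+1}=W$.
The assertion follows from Proposition \ref{interp}.
\end{proof}

\begin{remark}
The coefficient $2$ in \eqref{eq:range} has two sources. In Lemma \ref{equation},
a cone of codimension about $kc$ has to meet the variety $B$, whose codimension
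is also about $kc$. In Lemma \ref{section}, each of up to $k-1$ divisions may
cost $c$ dimensions. By Proposition \ref{interp}, the following is what our
approach leaves open in Zak's conjecture.

\medskip
{\bf Question.} {\it Let $j\geq 2$, $c\geq 2$ and $n>(j+1)(c-1)$. Is the union of
the $(j+1)$--secant lines of $X$ always a complete intersection which is smooth
along $X$?}
\end{remark}

\end{document}
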